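\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\bL}{\mathbb L}
\newcommand{\V}{\mathcal V}
\newcommand{\U}{\mathcal U}
\newcommand{\E}{\mathcal E}
\newcommand{\sI}{\mathsf I}
\newcommand{\sJ}{\mathsf J}
\newcommand{\bt}{\mathbf t}
\newcommand{\la}{\lambda}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title{Bethe algebras of quivers and their first Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The first Hamiltonians of the XXX type model associated to a quiver are the operators of quantum multiplication by divisors on Nakajima varieties. Maulik and Okounkov asked whether their joint spectrum is always simple, that is, whether divisors always generate the quantum cohomology. We show that the answer is negative, already in type $D_4$. We also prove that it is positive for every quiver when $v_i-w_i\le1$ at all vertices, where $v$ is the dimension vector and $w$ is the framing. This bound is sharp: in our counterexample $v_i-w_i=2$ at all vertices.
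\end{abstract}

\maketitle

\section{Introduction}

An $R$ matrix and a twist $q$ give a commutative algebra of transfer matrices, known as the Bethe algebra. Transfer matrices are complicated operators. Their first non-trivial coefficients in the spectral parameter are much simpler, and we call them the first Hamiltonians. A common strategy is to diagonalize only these, and to recover everything else from the simplicity of their spectrum.

Feigin, Jimbo, Miwa and Mukhin \cite{FJMM} took this route for quantum toroidal $\mathfrak{gl}_1$. They identified the first Hamiltonian with a projection of multiplication by $x_1+\dots+x_n$ in a shuffle module, and derived the Bethe equations. The resulting vectors diagonalize the other Hamiltonians because the spectrum is simple. They proposed to carry the method over to other quantum algebras, and named the quantum $K$-theory of Hilbert schemes as a motivation. One therefore wants to know, in general, whether the first Hamiltonians control the model.

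A general setting for this problem, in the additive case, is given by Maulik and Okounkov \cite{MO}. To any quiver with vertex set $I$ they attach a Yangian. It acts on the equivariant cohomology of the Nakajima varieties $X=X(v,w)$, $v,w\in\Z_{\ge0}^I$. The first Hamiltonians are the operators $D_\la$ of quantum multiplication by the divisors $\sum_i\la_ic_1(\V_i)$, where the $\V_i$ are the tautological bundles. Question 1 of \cite{MO} asks whether the $D_\la$ have simple joint spectrum, or equivalently whether the divisors generate the quantum cohomology of $X$.

The answer is positive for cotangent bundles of partial flag varieties of type $A$, where divisors separate the torus fixed points. It is positive for moduli spaces of framed sheaves on the plane \cite[Theorem 1.3.3]{MO}, which form the additive counterpart of \cite{FJMM}. A positive answer in general was anticipated in \cite{BMO}, and for Hilbert schemes of $A_n$ surfaces it was conjectured in \cite{MOb}. The property appears as a hypothesis in later work, see \cite[Remark 4.1]{KMP} and \cite{L}.

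\medskip

Our main result answers the question: {\it for every quiver, the first Hamiltonians have simple joint spectrum if $v_i-w_i\le1$ for all $i$. There is a variety of type $D_4$ with $v_i-w_i=2$ for all $i$ whose quantum cohomology is not generated by divisors.} See Corollary \ref{simple} and Theorem \ref{D4}.

Both halves are proved in a stronger form. For arbitrary $v,w$, the quantum cohomology is generated by one divisor together with the classes $c_k(\V_i)$, $1\le k\le v_i-w_i$, see Theorem \ref{main}. In the other direction, the multiplicities in the spectrum are unbounded, even when the total framing is large, see Theorem \ref{tails}.

\medskip

The counterexample comes from an automorphism of $X$. Transposing all maps of a quiver representation acts on $H^2(X)$ by $-1$. So does the longest element of the Weyl group of $D_4$. Their composition fixes the divisors but moves $ch_2$. It normally inverts the framing torus, so it does not act on equivariant quantum cohomology over a fixed base. A two-dimensional framing space is, however, self-dual up to a character, and in that case the automorphism commutes with the torus.

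The positive result uses the quantum Knizhnik--Zamolodchikov (qKZ) operators $K_j$, one for each framing parameter $a_j$. Their eigenvalues $k_j$ are related to the eigenvalues $d$ of $D_\la$ by $\partial_{a_j}d=\partial_\la\log k_j$, where $\partial_\la=\sum_i\la_iq_i\partial_{q_i}$. If two points of the spectrum share the value of $d$, then the ratios of their $k_j$ can be computed at $q=0$. For suitable $j$, the ratio is a rational function of $a_j$ whose zeros and poles lie in a half plane. On the other hand, we show that $K_j$ is unitary when $a_j$ is imaginary and $|q_i|=1$. The two facts force the ratio to be $1$. It follows that the subalgebra in question contains the $K_j$, and these supply the missing generators.

\medskip

Several ingredients have precedents. Millson and Toledano Laredo \cite{MTL} used the Chevalley involution to show that rational Casimir connections on zero weight spaces can be reducible. Our automorphism is a geometric relative of that involution. Deducing simple spectrum from a positive Hermitian form and a cyclic vector is a method of \cite{MTV}, \cite{FFR}. For a general quiver we obtain the form from the Hodge--Riemann relations of de Cataldo and Migliorini \cite{dCM}, in the spirit of the local Hodge theory of \cite{W}. Studying the $D_\la$ through the qKZ operators is the approach of \cite{MO}.

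We do not classify the pairs $(v,w)$ with simple spectrum outside the range $v_i-w_i\le1$. We work in cohomology throughout and do not treat the $K$-theoretic models.

\medskip

Section \ref{notation sec} recalls quiver varieties and the operators $D_\la$, $K_j$. The counterexamples are in Section \ref{multiple sec}. Section \ref{unitary sec} establishes unitarity, using a sign computation which is postponed to Appendix \ref{hodge sec}. The generation theorem is proved in Section \ref{simple sec}.

\section{Quiver varieties and Hamiltonians}\label{notation sec}

In this section we fix notation and state the known results which we use.

\subsection{Quiver varieties}
Let $Q$ be a quiver with vertex set $I$ and edge set $E$. Loops and multiple edges are allowed. Let $V=\oplus_iV_i$ and $W=\oplus_iW_i$ be graded spaces of dimensions $v$ and $w$. A framed representation consists of maps $B_e,B_{\bar e}$ along each edge $e$ and its opposite, and of graded maps $\sI:W\to V$, $\sJ:V\to W$. We set
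\begin{align*}
\mu=\sum_{e\in E}[B_e,B_{\bar e}]+\sI\sJ,\qquad
X_\theta(v,w)=\mu^{-1}(0)/\!\!/_\theta\prod_iGL(V_i).
\end{align*}
The stability parameter $\theta\in\Z^I$ is always generic. Unless stated otherwise, all $\theta_i$ are positive and we write $X=X(v,w)$. In this case a representation is stable if and only if the image of $\sI$ generates $V$. We assume that $X$ is not empty.

Write $W$ as a sum of lines $W^{(j)}$, where $W^{(j)}$ lies at the vertex $i(j)$. The torus $T=\C^\times\times A$ acts on $X$. The factor $\C^\times$ multiplies all maps by the same scalar. Its equivariant parameter is $t$, so the symplectic form has weight $2t$. The torus $A$ scales $W^{(j)}$ with weight $a_j$, and scales $B_e$, $B_{\bar e}$ with weights $m_e$, $m_{\bar e}=-m_e$. We set
\begin{align*}
\K=\C(t,m,a),\qquad H=H_T(X)\otimes_{H_T(pt)}\K,\qquad
(\alpha,\beta)=\int_X\alpha\beta .
\end{align*}
The integral is defined by localization to the projective variety $X^{\C^\times}$.

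The variety $X$ is smooth and connected \cite{N1}, \cite{CB}. The map $X\to\operatorname{Spec}\C[X]$ is a conical symplectic resolution \cite{BPW}, hence semismall \cite{K}. The ring $H_T(X)$ is free over $H_T(pt)$, and it is generated by the Chern classes of the tautological bundles $\V_i$ \cite{MN}. We refer to the last fact as Kirwan surjectivity.

For two stability parameters there is a flop isomorphism
\begin{align*}
\Phi:H_T(X_\theta)\to H_T(X_{\theta'}),
\end{align*}
see \cite[Section 4.10]{MO}. The varieties $X_\theta$ and $X_{\theta'}$ become equal when $\mu=0$ is deformed to $\mu=\zeta$ with generic central $\zeta$, and $\Phi$ is the specialization of the identity correspondence. It preserves degrees. Its transpose is the flop in the opposite direction, which is its inverse, so $\Phi$ is an isometry. If we forget the action of $\C^\times$, then $\Phi$ takes each characteristic class of the $\V_i$ to the class of the same name.

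\subsection{The first Hamiltonians}
Let $\Lambda=\K[[q_i]]_{i\in I}$. We denote by $QH$ the $\Lambda$-module $H[[q]]$ with the quantum product. A curve of class $\beta$ has weight $\prod_iq_i^{(c_1(\V_i),\beta)}$, and the sign shift $q_i\mapsto\pm q_i$ of \cite[Section 1.2]{MO} is included in the definition. We say that some classes {\it generate} $QH$ if they generate it over the fraction field of $\Lambda$.

For $\la\in\Z^I$, let $D_\la$ be the operator of quantum multiplication by $\sum_i\la_ic_1(\V_i)$. By \cite[Theorems 1.3.1, 1.3.2]{MO}, it belongs to the Bethe algebra and its matrix entries lie in $\K(q)$. Eigenvalues are taken in an algebraic closure. If the $D_\la$ have simple joint spectrum, then they generate $QH$, by a comparison of dimensions.

The operators $D_\la$ are defined for every $\theta$, and they are covariant under flops \cite[Section 1.3.2]{MO}:
\begin{align}\label{flop D}
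\Phi\,D_\la^{\theta}(q)\,\Phi^{-1}=D_\la^{\theta'}(q)+ct,\qquad c\in\R .
\end{align}
We need \eqref{flop D} only for Corollary \ref{simple}.

\subsection{The qKZ operators}
Let $\rho_j\subset A$ be the subgroup which scales $W^{(j)}$. Its fixed locus is
\begin{align*}
X_\theta^{\rho_j}=\bigsqcup_{v'+v''=v}
X_\theta(v',w-\delta_{i(j)})\times X_\theta(v'',\delta_{i(j)}).
\end{align*}
There are two stable envelopes $\Stab_\pm:H_T(X_\theta^{\rho_j})\to H_T(X_\theta)$, invertible over $\K$. We take them with the same polarization. For $\Stab_+$, the component $V\to W^{(j)}$ of $\sJ$ is an attracting direction. We use the following properties \cite[Chapter 3, Sections 4.4, 4.10]{MO}.
\begin{itemize}
\item[(S1)] The maps $\Stab_\pm$ are determined by the torus action, up to a common sign on each fixed component. If the attracting set of a component is closed, then on this component the envelope is, up to sign, the pullback to the attracting set followed by the pushforward to $X_\theta$.
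\item[(S2)] Up to a sign on each component, $\Stab_-^{-1}$ is the adjoint of $\Stab_+$.
\item[(S3)] The maps $\Stab_\pm$ intertwine the flop of $X_\theta$ with the flop of $X_\theta^{\rho_j}$.
\end{itemize}

The qKZ operator is
\begin{align}\label{K}
K_j(q)=\Stab_+\circ\,q^{v''}\circ\Stab_-^{-1}.
\end{align}
It has entries in $\K[q]$, and it is invertible over $\K(q)$. By (S2), it is symmetric with respect to $(\ ,\ )$. We set $\partial_\la=\sum_i\la_iq_i\partial_{q_i}$.

\begin{prop}[\cite{MO}]\label{qKZ}
The operator $K_j$ is an operator of quantum multiplication. Let $\tilde K,\tilde D$ be the matrices of $K_j,D_\la$ in the basis $\Stab_+(\gamma)$, where $\gamma$ runs over a homogeneous basis of $H_{T/\rho_j}(X^{\rho_j})$. Then
\begin{align}\label{compatible}
\partial_{a_j}\tilde D=(\partial_\la\tilde K)\tilde K^{-1}.
\end{align}
\end{prop}
\begin{proof}
The operator $K_j$ is the shift operator of $\rho_j$ with zero step. It commutes with all operators of quantum multiplication \cite[Sections 1.4, 8.3]{MO}, and these form a maximal commutative algebra. This gives the first statement.

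By \cite[Theorem 1.4.1]{MO}, the equations $\Psi(a_j+1)=\tilde K\Psi(a_j)$ and $\partial_\la\Psi=\tilde D\Psi$ are compatible. That is,
\begin{align*}
\partial_\la\tilde K=\tilde D|_{a_j\to a_j+1}\,\tilde K-\tilde K\tilde D .
\end{align*}
The operators $\tilde K$ and $\tilde D$ are homogeneous of degrees $0$ and $1$. The part of degree $0$ of this identity is \eqref{compatible}.
\end{proof}

\section{Multiple spectrum}\label{multiple sec}

In this section we construct the counterexamples. All quivers here are trees. The edge parameters can then be absorbed into the linearizations of the $\V_i$, so we set $m_e=0$.

\subsection{An automorphism}
Let $\Gamma$ be the diagram $D_4$, with central vertex $c$ and outer vertices $1,2,3$. Its highest root
\begin{align*}
\omega=\sum_{i\in\Gamma}\omega_i\alpha_i=2\alpha_c+\alpha_1+\alpha_2+\alpha_3
\end{align*}
is the fundamental weight of $c$. Suppose that $\Gamma$ is a full subquiver of $Q$ and that $v|_\Gamma=2\omega$. We call $\Gamma$ a {\it tail} attached to a two-dimensional space $U$ in either of the following cases.
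\begin{itemize}
\item[(a)] We have $Q=\Gamma$, $w=2\delta_c$ and $U=W$.
\item[(b)] We have $w|_\Gamma=0$, and exactly one edge leaves $\Gamma$. It joins $c$ to a vertex $0$ with $v_0=2$, and $U=V_0$.
\end{itemize}
Let $\U$ be the bundle associated to $U$. For $i\in\Gamma$ we set
\begin{align*}
\E_i=\V_i-\omega_i\,\U\in K_A(X).
\end{align*}
These classes have rank zero.

\begin{prop}\label{auto}
Given a tail $\Gamma$, there is an automorphism $g$ of $X$ which commutes with $T$, and such that in $K_A(X)$
\begin{align}\label{g}
g^*\V_i=\V_i\quad(i\notin\Gamma),\qquad
g^*\E_i=-\E_i^\vee\otimes\det\U\quad(i\in\Gamma).
\end{align}
\end{prop}
\begin{proof}
We construct $g$ in two steps. We choose the positive vector $\theta$ so that the finitely many stability parameters met below are generic.

First we transpose the tail. Replace $V_i$ by $V_i^*\otimes\det U$ for $i\in\Gamma$, and identify $U^*\otimes\det U$ with $U$. For each edge of $\Gamma$, and for the pair of maps between $U$ and $V_c$, replace $(B_e,B_{\bar e})$ by $(B_{\bar e}^{\,\mathsf t},-B_e^{\mathsf t})$. For $i\in\Gamma$, the component $\mu_i$ becomes $-\mu_i^{\mathsf t}$.

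In case (b) we must also check the vertex $0$. Let $N\in\operatorname{End}U$ be the contribution of the connecting edge to $\mu_0$. It becomes $-N^{\mathsf t}$, which under our identification equals $N-\Tr N$. Since $\Tr N+\sum_{i\in\Gamma}\Tr\mu_i=0$, we have $\Tr N=0$ on $\mu^{-1}(0)$.

Thus we obtain an automorphism of $\mu^{-1}(0)$ which commutes with $\C^\times$. It intertwines the actions of the gauge group and of $A$ through the involution
\begin{align*}
h_i\mapsto(h_i^{\mathsf t})^{-1}\det h_U\qquad(i\in\Gamma),
\end{align*}
where $h_U$ is the element acting on $U$. Hence it induces a $T$-equivariant isomorphism $X_\theta\to X_{\theta'}$. Here $\theta'_i=-\theta_i$ for $i\in\Gamma$, in case (b) we have $\theta'_0=\theta_0+\theta\cdot2\omega$, and the other components are unchanged. The pullback of $\E_i$ is $\E_i^\vee\otimes\det\U$.

Next we apply reflection functors \cite{N2}, \cite{Ma}. The maps at a vertex $i$ form a complex $V_i\to\tilde V_i\to V_i$, where $\tilde V_i$ is the sum of $W_i$ and of the spaces at the neighbouring vertices. The reflection at $i$ replaces $V_i$ by the kernel of the second map or by the cokernel of the first, according to the sign of the $i$-th stability parameter. It is a $T$-equivariant isomorphism onto the quiver variety with stability parameter transformed by the simple reflection $s_i$.

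For $i\in\Gamma$ we have $\dim\tilde V_i=2v_i$, so $v$ does not change. In $K_A$ the new bundle is $\tilde\V_i-\V_i$. Equivalently, $\E_i$ is replaced by $\sum_l\E_l-\E_i$, the sum being over the neighbours of $i$ in $\Gamma$. So $\sum_i\E_i\alpha_i$ transforms in the reflection representation.

We apply a sequence of reflections representing the longest element $w_0$ of the Weyl group of $\Gamma$. Since $w_0=-1$ on the root lattice of $\Gamma$, each $\E_i$ changes sign, and $\theta'_i$ returns to $\theta_i$ for $i\in\Gamma$. In case (b), the vector $\alpha_0+\omega$ is orthogonal to $\Gamma$, so $w_0\alpha_0=\alpha_0+2\omega$. The new parameter at $0$ is therefore $\theta'_0+\theta'\cdot2\omega=\theta_0$. We have returned to $X_\theta$, and the composition $g$ satisfies \eqref{g}.
\end{proof}

\begin{cor}\label{fixes}
The map $g^*$ is a $\Lambda$-algebra automorphism of $QH$ which fixes all $c_1(\V_i)$.
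\end{cor}
\begin{proof}
Since $\E_i$ has rank zero, \eqref{g} gives $g^*c_1(\V_i)=c_1(\V_i)+c_it$ for some constant $c_i$. The map $g$ permutes the components of $X^T$. Summing the weights of $\det\V_i$ over these components, we get $c_i=0$. In particular $g$ preserves the degrees of curves. Being a $T$-equivariant automorphism, it then preserves the quantum product.
\end{proof}

\subsection{The examples}

\begin{thm}\label{D4}
Let $Q=D_4$, $v=4\delta_c+2\delta_1+2\delta_2+2\delta_3$ and $w=2\delta_c$. Then $QH$ has rank $49$, and the subalgebra generated by the divisors has rank at most $39$. In particular, the joint spectrum of the $D_\la$ is not simple.
\end{thm}

The same variety occurs for every quiver which has $D_4$ as a full subquiver. This includes all Dynkin quivers of types $D$ and $E$.

\begin{thm}\label{tails}
Let $Q$ consist of a vertex $0$ with $v_0=2$ and of $k$ tails attached to $V_0$. Let $w=n\delta_0$ with any $n\ge2$. Then the $D_\la$ have a joint generalized eigenspace of dimension at least $(5/3)^k$.
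\end{thm}

\begin{proof}[Proof of Theorems \ref{D4} and \ref{tails}]
In the first theorem we put $k=1$. Let $Y$ be the quiver variety of $\Gamma$ with dimension vector $\omega$ and framing $\delta_c$. It is the minimal resolution of the Kleinian singularity $D_4$. The space $H^*(Y)$ has dimension $5$, and it is spanned by $1$ and the four classes $c_1(\V_i)$.

Consider the component $Z$ of $X^A$ on which $V=V^{(1)}\oplus V^{(2)}$, where $V^{(p)}$ is generated by $W^{(p)}$ and has dimension $\omega$ on each tail. In case (b) we require $V^{(p)}$ to have dimension one at the vertex $0$, so that $V_0^{(p)}\simeq W^{(p)}$. In both cases $Z=(Y\times Y)^k$.

Let $z_1,z_2$ be the characters of $W^{(1)},W^{(2)}$. On $Z$ we have
\begin{align*}
\U=z_1+z_2,\qquad \E_i=z_1\E_i^{(1)}+z_2\E_i^{(2)},
\end{align*}
where $\E_i^{(p)}=\V_i^{(p)}-\omega_i$ has rank zero. Let $g$ be the automorphism of one of the tails. By \eqref{g}, it preserves the $A$-characters of the fibres of all $\V_i$ at points of $Z$, so $g(Z)=Z$. Comparing $A$-weights in \eqref{g}, we find for $i$ in this tail
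\begin{align*}
g^*\E_i^{(1)}=-\bigl(\E_i^{(2)}\bigr)^\vee,\qquad
g^*\E_i^{(2)}=-\bigl(\E_i^{(1)}\bigr)^\vee .
\end{align*}
Thus $g^*$ exchanges $c_1(\V_i^{(1)})$ and $c_1(\V_i^{(2)})$. It acts on $H^*(Z)=(H^*(Y)^{\otimes2})^{\otimes k}$ by transposing the two factors of this tail. The space $H^*(Z)$ has dimension $25^k$, and the invariants of all $k$ automorphisms have dimension $15^k$.

By localization, $Z$ defines an idempotent in $H$. It lifts uniquely to an idempotent $e\in QH$, which is invariant by uniqueness. The algebra $e\,QH$ has rank $25^k$. By semicontinuity, its invariants have rank at most $15^k$. By Corollary \ref{fixes}, they contain the image of the subalgebra generated by the divisors. So the $D_\la$ have at most $15^k$ distinct joint eigenvalues on $e\,QH$. This proves Theorem \ref{tails}.

In Theorem \ref{D4}, the variety $X^A$ is the union of the products $X(v',\delta_c)\times X(v'',\delta_c)$ with $v'+v''=2\omega$. The variety $X(v',\delta_c)$ is non-empty exactly when $\omega-v'$ is a weight of the adjoint representation, and it is a point when this weight is a root \cite{N1}. Hence $X^A$ consists of $Z$ and $24$ points. The rank of $QH$ is $25+24$, and the rank of the invariants is at most $15+24$.
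\end{proof}

The invariants of $g^*$ form a proper subspace of $H$ which is preserved by all $D_\la(q)$. So the quantum connection of these varieties is reducible as well.

\section{Unitarity}\label{unitary sec}

In this section $Q$, $v$ and $w$ are arbitrary. We show that the $K_j$ are unitary on a Zariski dense set of parameters.

\subsection{The map $\sigma$}
Transposition of all maps,
\begin{align*}
(B_e,B_{\bar e},\sI,\sJ)\mapsto
(B_{\bar e}^{\,\mathsf t},B_e^{\mathsf t},\sJ^{\mathsf t},\sI^{\mathsf t}),
\end{align*}
takes $\mu$ to $\mu^{\mathsf t}$ and defines an isomorphism $\tau:X_\theta\to X_{-\theta}$. We have $\tau^*\V_i=\V_i^\vee$. The map $\tau$ commutes with $\C^\times$ and inverts $A$. Hence $\tau^*$ is semilinear over the involution $\iota(t,m,a)=(t,-m,-a)$. We set
\begin{align*}
\sigma=\tau^*\circ\Phi:\ H_T(X)\to H_T(X),
\end{align*}
where $\Phi$ is the flop from $\theta$ to $-\theta$. This map is defined over $\R$ and preserves degrees.

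\begin{lem}\label{sigma}
We have $(\sigma\alpha,\sigma\beta)=\iota(\alpha,\beta)$. On the ordinary cohomology $H^{2k}(X)$, the map $\sigma$ acts by $(-1)^k$. Moreover,
\begin{align}\label{sigma K}
\sigma K_j(q)=K_j(q^{-1})^{-1}\sigma,\qquad
\sigma D_\la(q)=\bigl(ct-D_\la(q^{-1})\bigr)\sigma,
\end{align}
with $c\in\R$.
\end{lem}
\begin{proof}
The first statement holds because $\Phi$ is an isometry and $\tau$ is an isomorphism. The second follows from Kirwan surjectivity, since $\Phi$ preserves tautological classes and $\tau^*$ dualizes the $\V_i$.

By (S3), the flop intertwines the operators \eqref{K} on $X_\theta$ and $X_{-\theta}$. The map $\tau$ preserves $v''$ and inverts $\rho_j$. By (S1), it exchanges $\Stab_+$ and $\Stab_-$, up to signs which cancel in \eqref{K}. So $\tau^*$ intertwines $K_j(q)$ on $X_{-\theta}$ with
\begin{align*}
\Stab_-\circ\,q^{v''}\circ\Stab_+^{-1}=K_j(q^{-1})^{-1}.
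\end{align*}
Finally, $\tau^*$ changes the sign of each $c_1(\V_i)$, so it intertwines $D_\la(q)$ on $X_{-\theta}$ with $-D_\la(q^{-1})$. Together with \eqref{flop D}, this gives the last formula.
\end{proof}

\subsection{The Hermitian form}
For $\bt=(t,m,a)\in\operatorname{Lie}T$, let $H_\bt$ be the specialization of $H_T(X,\C)$ at $\bt$. We call $(\bt,q)$ a {\it unitary point} if $t$ is real, all $m_e,a_j$ are imaginary, $\bt$ lies in a sufficiently small fixed neighbourhood of $(1,0,0)$, and all $|q_i|=1$. Unitary points are Zariski dense.

\begin{prop}\label{unitary}
At a unitary point, $H_\bt$ has a positive definite Hermitian form with the following properties. Whenever they are defined at this point, $K_j$ is unitary, and $D_\la$ is skew-Hermitian up to adding a real constant.
\end{prop}
\begin{proof}
We have $\bar\bt=\iota(\bt)$. Hence $\Theta\beta=\sigma(\bar\beta)$ is a well defined antilinear operator on $H_\bt$. The pairing $(\ ,\ )$ is regular near $(1,0,0)$, and we set
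\begin{align*}
h(\alpha,\beta)=(\alpha,\Theta\beta).
\end{align*}
Since $\bar q=q^{-1}$, formulas \eqref{sigma K} give $\Theta K_j=K_j^{-1}\Theta$ and $\Theta D_\la=(ct-D_\la)\Theta$. The operators $K_j$ and $D_\la$ are symmetric. Therefore
\begin{align*}
h(K_j\alpha,K_j\beta)=h(\alpha,\beta),\qquad
h(D_\la\alpha,\beta)+h(\alpha,D_\la\beta)=ct\,h(\alpha,\beta).
\end{align*}
The same identities hold for the Hermitian part of $h$. By continuity, it remains to check that this part is positive definite at $\bt=(1,0,0)$.

At this point, let $F_k\subset H_\bt$ be the image of $H^{2k}_{\C^\times}(X,\R)$, and let $P_k=F_k\cap F_{k-1}^\perp$. By Proposition \ref{hodge}, the real part of $H_\bt$ is the orthogonal sum of the $P_k$, and $(-1)^k(\ ,\ )$ is positive definite on $P_k$. The isometry $\sigma$ preserves each $F_k$, hence each $P_k$. Since $P_k\simeq F_k/F_{k-1}=H^{2k}(X,\R)$, it acts on $P_k$ by $(-1)^k$. So $h$ is positive definite.
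\end{proof}

\begin{cor}\label{diagonalizable}
The operators $K_j$ and $D_\la$ are diagonalizable over the algebraic closure of $\K(q)$.
\end{cor}
\begin{proof}
Let $M$ be one of them, and let $p$ be the square free part of its characteristic polynomial. Then $p(M)$ is nilpotent. At a unitary point where it is defined, $p(M)$ is also a normal operator, so it vanishes there. By density, $p(M)=0$.
\end{proof}

\section{Generators and simple spectrum}\label{simple sec}

In this section we prove the positive results. We set
\begin{align*}
\mathcal C=\{c_k(\V_i)\mid i\in I,\ 1\le k\le v_i-w_i\}.
\end{align*}

\subsection{The limit $q=0$}
Let $Q_i(u)=\prod_\xi(u-\xi)$, where $\xi$ runs over the equivariant Chern roots of $\V_i$. By localization,
\begin{align*}
H=\bigoplus_FH^*(F)\otimes\K,
\end{align*}
where $F$ runs over the components of $X^T$. Each summand is a local algebra with residue field $\K$. We write $\gamma(F)\in\K$ for the value of $\gamma\in H$ at the corresponding point. The value of $Q_i(u)$ is the polynomial $Q_i^F(u)$ whose roots are the weights of $\V_i|_F$.

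We call $j$ {\it occupied} on $F$ if $\sI(W^{(j)})\ne0$ there, and {\it empty} otherwise. Since the image of $\sI$ generates $V$, every weight of $\V_i|_F$ has the form
\begin{align}\label{weights}
x=a_l-t-\sum_e(t+m_e),
\end{align}
where $l$ is occupied and $e$ runs over a path in the doubled quiver. If $l$ is occupied, then $\sI(W^{(l)})$ is a trivial summand of $\V_{i(l)}|_F$, of weight $a_l-t$.

By \eqref{weights}, the class $Q_{i(j)}(a_j+t)$ is invertible in $H$. We set
\begin{align*}
Y_j=\frac{Q_{i(j)}(a_j-t)}{Q_{i(j)}(a_j+t)}\in H .
\end{align*}
If $j$ is occupied on $F$, then $Y_j|_F=0$. If $j$ is empty on $F$, then $a_j$ does not occur in \eqref{weights}, and $Y_j(F)\neq0$.

\begin{lem}\label{constant term}
Up to sign, $K_j(0)$ is the operator of cup product with $Y_j$.
\end{lem}
\begin{proof}
Let $i=i(j)$, and let $X'=X(v,w-\delta_i)$ be the part of $X^{\rho_j}$ where $v''=0$. The closed subvariety $\{\sI(W^{(j)})=0\}$ is the total space of the bundle $\Hom(\V_i,W^{(j)})$ over $X'$. It is the attracting set of $X'$, and it meets no other fixed component. Its normal bundle is $\Hom(W^{(j)},\V_i)$.

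By (S1) and (S2), $K_j(0)$ is, up to sign, the restriction of $\Stab_+$ to $X'$ composed with its adjoint. By localization, this is multiplication by a class which vanishes on the other components of $X^{\rho_j}$ and on $X'$ equals
\begin{align*}
\pm\frac{e(\Hom(W^{(j)},\V_i))}{e(\Hom(\V_i,W^{(j)}))}
=\pm\prod_\xi\frac{\xi-a_j+t}{a_j-\xi+t}.
\end{align*}
This class is $\pm Y_j$.
\end{proof}

\begin{lem}\label{classical}
\begin{enumerate}
\item If the classes in $\mathcal C$ and all $Y_j$ have the same values at $F$ and $F'$, then $F=F'$.
\item The algebra $H^*(F)\otimes\K$ is generated by $\mathcal C$ and by those $Y_j$ for which $j$ is empty on $F$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The two components have the same empty indices. Fix a vertex $i$. Suppose first that some $j$ with $i(j)=i$ is empty. The variable $a_j$ does not occur in $Q_i^F$ or $Q_i^{F'}$. So $Y_j(F)=Y_j(F')$ says that the rational function $Q_i^F/Q_i^{F'}$ has period $2t$, and it must be $1$.

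Suppose next that all $j$ at $i$ are occupied. The values of $\mathcal C$ agree, so $Q_i^F-Q_i^{F'}$ has degree less than $w_i$. It vanishes at the $w_i$ points $a_j-t$, so it is zero. Thus $Q_i^F=Q_i^{F'}$ for all $i$, and $F=F'$ by Kirwan surjectivity.

(2) Let $\delta:H^*(F)\otimes\K\to\K$ be a derivation at the unique point which kills the listed classes. We must show that $\delta=0$. By Kirwan surjectivity, it is enough to show that $\delta Q_i(u)=0$ for each $i$.

Let $n$ be the number of occupied indices at $i$. The polynomial $\delta Q_i(u)$ has degree less than $v_i$. Its degree is also less than $w_i$, because $\delta$ kills $\mathcal C$. It is divisible by $u-a_l+t$ for every occupied $l$ at $i$. Hence
\begin{align*}
R(u)=\delta Q_i(u)/Q_i^F(u)
\end{align*}
lies in a space $\mathcal R$ of rational functions vanishing at infinity, with $\dim\mathcal R\le w_i-n$. The space $\mathcal R$ has a basis $R_1,R_2,\dots$ in which the variables $a_j$ with $j$ empty do not occur.

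For each of the $w_i-n$ empty indices $j$ at $i$, the condition $\delta Y_j=0$ reads
\begin{align}\label{linear}
R(a_j-t)-R(a_j+t)=0 .
\end{align}
The functions $R_p(u-t)-R_p(u+t)$ are linearly independent, since a periodic rational function vanishing at infinity is zero. The matrix of their values at $w_i-n$ independent variables therefore has rank $\dim\mathcal R$. So \eqref{linear} implies $R=0$.
\end{proof}

\subsection{Generators}

\begin{thm}\label{main}
Let $Q,v,w$ be arbitrary, and let $\la\in\Z_{>0}^I$. Then $QH$ is generated by the divisor $\sum_i\la_ic_1(\V_i)$ together with the classes $c_k(\V_i)$, $1\le k\le v_i-w_i$.
\end{thm}
\begin{proof}
By Proposition \ref{qKZ}, we may regard $K_j$ and $D_\la$ as elements of $QH$. Since $\Lambda$ is a complete local ring, $QH=\prod_FQH_F$, where $QH_F$ is local and reduces to $H^*(F)\otimes\K$ at $q=0$. Lemmas \ref{constant term} and \ref{classical}, with Nakayama's lemma, give two facts.
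\begin{itemize}
\item[(G1)] The algebra $QH$ is generated over $\Lambda$ by $\mathcal C$ and all $K_j$.
\item[(G2)] The algebra $QH_F$ is generated over $\Lambda$ by $\mathcal C$ and the $K_j$ with $j$ empty on $F$.
\end{itemize}

Substitute $q_i=s^{\la_i}y_i$. This embeds $\Lambda$ into the algebraically closed field
\begin{align*}
\bL=\bigcup_{n\ge1}\overline{\K(y)}((s^{1/n})).
\end{align*}
The derivation $\partial_\la$ becomes $s\partial_s$, and $\partial_{a_j}$ extends to $\bL$ coefficientwise. Let $\mathcal S\subset QH\otimes_\Lambda\bL$ be the subalgebra generated by $D_\la$ and $\mathcal C$. We have to show that it is the whole algebra.

A point of the spectrum is an $\bL$-algebra homomorphism $b:QH\otimes_\Lambda\bL\to\bL$. On $QH$ it factors through one of the algebras $QH_F$. By integrality, the values of $b$ on $QH$ have no negative powers of $s$, and at $s=0$ they are the values at $F$.

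Suppose that two points $b,b'$, lying over $F,F'$, agree on $\mathcal S$. We prove that $b=b'$ in three steps.

\medskip

{\it Step 1: the ratios $r_j=b(K_j)/b'(K_j)$ do not depend on $s$.} We use the basis of Proposition \ref{qKZ}. Let $P$ be the projector onto the local summand of $b$, and let $n=\Tr P$. For any derivation $\partial$, the matrix $\partial P$ is off-diagonal with respect to $P$. So $\partial\Tr(PM)=\Tr(P\,\partial M)$ whenever $M$ commutes with $P$. By Corollary \ref{diagonalizable}, we have $P\tilde K=b(K_j)P$. Using \eqref{compatible}, we obtain
\begin{align*}
n\,\partial_{a_j}b(D_\la)=\Tr(P\,\partial_{a_j}\tilde D)
=\Tr\bigl(P\,(\partial_\la\tilde K)\tilde K^{-1}\bigr)
=n\,\frac{\partial_\la b(K_j)}{b(K_j)}.
\end{align*}
The same holds for $b'$. Since $b(D_\la)=b'(D_\la)$, we get $s\partial_sr_j=0$.

\medskip

{\it Step 2: $r_j=1$ if $j$ is empty on $F$.} At $s=0$ we have $b(K_j)=\pm Y_j(F)$ and $b'(K_j)=\pm Y_j(F')$, with the same sign. Since $r_j$ is a non-zero constant in $s$, the components $F$ and $F'$ have the same empty indices. For an empty $j$ we find that $r_j=Y_j(F)/Y_j(F')$ belongs to $\K$.

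The operators $K_j$ and $r_jK_j$ have a common eigenvalue, so the resultant of their characteristic polynomials vanishes identically. By Proposition \ref{unitary}, it follows that $|r_j|=1$ at all unitary points where $r_j$ and $K_j$ are defined.

Fix generic unitary values of all parameters except $u=a_j$. Then
\begin{align*}
r_j(u)=\prod_x\frac{u-x-t}{u-x+t}\ \prod_{x'}\frac{u-x'+t}{u-x'-t},
\end{align*}
where $x$ and $x'$ are the weights of $\V_{i(j)}$ on $F$ and $F'$. By \eqref{weights}, these weights do not involve $u$, and their real parts are at most $-t$. So all zeros and poles of $r_j$ lie in the half plane $\operatorname{Re}u\le0$.

On the other hand, $|r_j|=1$ on an interval of the imaginary axis. Hence
\begin{align*}
r_j(u)\,\overline{r_j(-\bar u)}=1
\end{align*}
identically. Thus the reflection $u\mapsto-\bar u$ exchanges the zeros and the poles. A zero or pole would have to lie on the imaginary axis, where it would be both. So $r_j$ is constant in $u$, and $r_j=r_j(\infty)=1$. By density, $r_j=1$ in $\K$.

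\medskip

{\it Step 3: $b=b'$.} By Step 2, we have $Y_j(F)=Y_j(F')$ for all $j$, both sides being zero when $j$ is occupied. The classes in $\mathcal C$ have the same values at $F$ and $F'$, since $b$ and $b'$ agree on them. By Lemma \ref{classical}, $F=F'$. Now $b$ and $b'$ agree on the generators (G2) of $QH_F$, so $b=b'$.

\medskip

We have shown that $\mathcal S$ separates the points of the spectrum. It therefore contains all idempotents of $QH\otimes_\Lambda\bL$. By Corollary \ref{diagonalizable}, each $K_j$ is a linear combination of idempotents, so $K_j\in\mathcal S$. The theorem follows from (G1).
\end{proof}

\subsection{Simple spectrum}

\begin{cor}\label{simple}
Let $Q$ be any quiver, and let $\theta$ be any generic stability parameter.
\begin{enumerate}
\item If $v_i-w_i\le1$ for all $i$, then the operators $D_\la$ on $X_\theta(v,w)$ have simple joint spectrum, and the divisors generate the quantum cohomology.
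\item If $v_i\le w_i$ for all $i$, then each single operator $D_\la$ with $\la\in\Z^I_{>0}$ has simple spectrum.
\end{enumerate}
\end{cor}
\begin{proof}
Let $\theta$ be positive. In case (1) the set $\mathcal C$ consists of divisors, and in case (2) it is empty. By Theorem \ref{main}, the operators in question generate an algebra of dimension $\dim H$. They commute, and they are diagonalizable by Corollary \ref{diagonalizable}. Hence their joint eigenspaces are lines. The statement passes to other $\theta$ by \eqref{flop D}.
\end{proof}

The transfer matrices commute with the $D_\la$. So in the range of Corollary \ref{simple}, every joint eigenvector of the first Hamiltonians is an eigenvector of the whole Bethe algebra. This is the analogue, for an arbitrary quiver, of the last step of the argument of \cite{FJMM}.

For the variety of Theorem \ref{D4} we have $v_i-w_i=2$ at all four vertices. By Theorem \ref{main}, its quantum cohomology is generated by the classes $c_1(\V_i)$ and $c_2(\V_i)$. By Theorem \ref{D4}, the second Chern classes cannot be omitted. So the constant $1$ in Corollary \ref{simple} is the best possible.

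\appendix

\section{Hodge--Riemann relations}\label{hodge sec}

In this appendix we compute the signs used in Proposition \ref{unitary}. Cohomology is taken with real coefficients.

Let $\dim X=2d$, and let $C\subset X$ be the fibre over the vertex of the cone $\operatorname{Spec}\C[X]$. By semismallness, $\dim C\le d$. Since $X$ is homotopy equivalent to $C$, we have $H^k(X)=0$ for $k>2d$.

Let $F_k$ be the image of $H^{2k}_{\C^\times}(X)$ in $H_{\C^\times}(X)/(t-1)$. Since $H_{\C^\times}(X)$ is free over $\R[t]$, we have $F_k\simeq H^{2k}_{\C^\times}(X)$ and $F_k/F_{k-1}=H^{2k}(X)$. In particular $F_d$ is the whole space. We evaluate $(\ ,\ )$ at $t=1$ and set $P_k=F_k\cap F_{k-1}^\perp$.

\begin{prop}\label{hodge}
For $0\le k\le d$, the form $(-1)^k(\ ,\ )$ is positive definite on $P_k$, and $F_k=F_{k-1}\oplus P_k$.
\end{prop}
\begin{proof}
Let $\C^\times$ act on $\C$ with weight one, and set
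\begin{align*}
\bar X=\bigl((X\times\C)\setminus(C\times0)\bigr)/\C^\times .
\end{align*}
This is a projective orbifold of dimension $2d$. It is the union of $X$ and a divisor $X_\infty$. Restriction defines a ring homomorphism $\kappa:H_{\C^\times}(X)\to H^*(\bar X)$. It is bijective in degrees at most $2d$, because $C\times0$ has codimension at least $d+1$.

The class $L=\kappa(t)$ is the class of $X_\infty$. It is the pullback of an ample class under the map $\bar X\to\operatorname{Proj}\C[X\times\C]$. This map is semismall, since $X\to\operatorname{Spec}\C[X]$ is.

We claim that for $\gamma\in H^{4d}_{\C^\times}(X)$,
\begin{align}\label{integral}
\int_{\bar X}\kappa(\gamma)=\int_X\gamma .
\end{align}
The action of $\C^\times$ on the factor $X$ descends to $\bar X$ and fixes $X_\infty$ pointwise. The pullback of $\gamma$ to $X\times\C$ gives an equivariant lift of $\kappa(\gamma)$. This lift restricts to $\gamma$ on $X$. Its restriction to $X_\infty$ is the image of $\gamma$ in $H^{4d}_{\C^\times}(X\setminus C)=H^{4d}(X_\infty)$, which is zero for dimension reasons. Now \eqref{integral} is the localization formula on $\bar X$.

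By \eqref{integral}, for $\alpha\in F_k$ and $\beta\in F_l$ with $k,l\le d$ we have
\begin{align*}
(\alpha,\beta)=\int_{\bar X}\kappa(\alpha)\kappa(\beta)L^{2d-k-l}.
\end{align*}
Let $0\ne\alpha\in P_k$. Then $\kappa(\alpha)L^{2d-2k+1}$ is orthogonal to $\kappa(F_{k-1})=H^{2k-2}(\bar X)$, so it vanishes by Poincar\'e duality. Thus $\kappa(\alpha)$ is a non-zero primitive class. By Kirwan surjectivity, it is a polynomial in Chern classes of algebraic bundles, so it has type $(k,k)$.

By \cite[Theorem 2.1]{KV}, there is a finite surjective map $f:X'\to\bar X$ from a smooth projective variety. The map $f^*$ is injective and multiplies integrals by $\deg f>0$. The class $f^*L$ is again the pullback of an ample class under a semismall map. By \cite[Theorem 2.3.1]{dCM}, such a class satisfies the Hodge--Riemann relations. Applying them to the primitive class $f^*\kappa(\alpha)$, we get $(-1)^k(\alpha,\alpha)>0$.

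By induction on $k$, the form is non-degenerate on $F_{k-1}$. Hence $F_k=F_{k-1}\oplus P_k$.
\end{proof}

\end{document}
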